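\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\str}{\mathbf}
\newcommand{\Q}{\mathbb Q}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\eq}{\mathrm{eq}}

\title[On pseudoplanes and algebraic closure]{On pseudoplanes and algebraic closure in homogeneous structures}
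\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Thomas proved in 1998 that no pseudoplane is homogeneous in a finite
binary language. We remove the restriction on the arity: a structure
homogeneous in a finite relational language interprets neither a
pseudoplane nor a sparse graph with all degrees infinite. This answers
a question of Evans, Hubi\v cka, and Ne\v set\v ril. More precisely, in
every interpretable graph omitting some $K_{t,t}$, each edge has an
endpoint which is algebraic over the other endpoint and the parameters
of the interpretation.

We also show that, in every such structure, the maximum size of the
algebraic closure of $N$ points is $\Theta(N^w)$ for an integer $w$.
This strengthens Macpherson's theorem that these structures interpret
no infinite group. As an application, we reduce Kone\v cn\'y's question
on strong amalgamation for homogeneous hypertournaments to the exchange
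property for algebraic closure.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
We call a countably infinite structure in a finite relational language
\emph{finitely homogeneous} if each isomorphism between two of its finite
substructures is the restriction of an automorphism. The \emph{algebraic
closure} $\acl(A)$ of a finite set $A$ is the union of the finite orbits
of the pointwise stabiliser of $A$. It measures the failure of strong
amalgamation: the age has strong amalgamation exactly when every finite
set is its own algebraic closure.

Classifications of finitely homogeneous structures mostly concern binary
languages, and much less is known about what can happen in higher arities.
For example, Sullivan~\cite{Sul26} recently found continuum many
homogeneous $n$-hypertournaments for each $n\ge3$.
Kone\v cn\'y~\cite{Kon26} conjectured a complete list, but pointed out
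that even the triviality of their algebraic closure is unknown. Behind
this lies an older problem: how complicated can algebraic closure be in a
finitely homogeneous structure?

The standard test case is the following. A \emph{weak pseudoplane} is a
nonempty bipartite graph of \emph{points} and \emph{lines} in which all
degrees are infinite and two distinct lines share only finitely many
points. It is a \emph{pseudoplane} if, in addition, two distinct points
lie on only finitely many common lines. Lachlan~\cite{Lac74} conjectured
that no pseudoplane is $\omega$-categorical, and Hrushovski~\cite{Hru88}
refuted this by a predimension construction. His example is not finitely
homogeneous. Thomas~\cite{Tho98} proved that there is no binary
homogeneous weak pseudoplane, leaving higher arities open.

The problem reappeared in structural Ramsey theory. A graph is
\emph{sparse} if, for some $c$, each of its finite subgraphs has at most
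$c$ times as many edges as vertices. Evans, Hubi\v cka, and
Ne\v set\v ril~\cite{EHN19} used a sparse graph with all degrees infinite
to obtain the first $\omega$-categorical structure with no precompact
Ramsey expansion. They asked whether such a graph can be interpreted in
a finitely homogeneous structure~\cite[Question~7.2]{EHN19}, and recalled
the pseudoplane problem alongside it. We settle both problems.

\begin{theorem}\label{thm:pseudoplane}
A finitely homogeneous structure interprets neither a weak pseudoplane
nor a nonempty sparse graph with all degrees infinite.
\end{theorem}

Interpretations are allowed to use parameters.
Theorem~\ref{thm:pseudoplane} follows from a description of the
interpretable graphs which are \emph{$K_{t,t}$-free}, that is, have no
complete bipartite subgraph (induced or not) with $t$ vertices on each
side.

\begin{theorem}\label{thm:edges}
Let $\str G$ be a $K_{t,t}$-free graph interpretable in a finitely
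homogeneous structure with parameters from a finite set $C$. Then every
edge $xy$ of $\str G$ satisfies $x\in\acl(C\cup\{y\})$ or
$y\in\acl(C\cup\{x\})$.
\end{theorem}

\medskip

Our second main result concerns the size of algebraic closures. Under
$\omega$-categoricity alone, the closure of $N$ points can have
exponential size, as in vector spaces over a finite field, or doubly
exponential size, as in the atomless Boolean algebra. A finite relational
language forces polynomial growth, also in imaginary sorts (see
Section~\ref{sec:prelim} for definitions).

\begin{theorem}\label{thm:growth}
Let $\str M$ be finitely homogeneous and let $D$ be a nonempty definable
set in $\str M^{\eq}$. There is an integer $w\ge0$ such that
\[
 \max\bigl\{|\acl(A)\cap D| : A\subseteq M,\ |A|\le N\bigr\}=\Theta(N^w)
 \qquad\text{as }N\to\infty.
\]
\end{theorem}

This strengthens Macpherson's theorem~\cite{Mac91} that no infinite group
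is interpretable in a finitely homogeneous structure, see
Remark~\ref{rem:groups}. It also has a consequence for amalgamation.
Recall that algebraic closure has the \emph{exchange property} if
$b\in\acl(A\cup\{a\})\setminus\acl(A)$ implies $a\in\acl(A\cup\{b\})$.

\begin{corollary}\label{cor:exchange}
Let $\str M$ be finitely homogeneous. If algebraic closure on $M$ has the
exchange property, then $\acl(A)=\bigcup_{a\in A}\acl(a)$ in $M$ for every
nonempty finite $A\subseteq M$. In particular, if $\Aut(\str M)$ is
primitive, then the age of $\str M$ has strong amalgamation if and only
if algebraic closure on $M$ has the exchange property.
\end{corollary}

The last assertion applies to all countably infinite homogeneous
$n$-hypertournaments and $n$-uniform hypergraphs with $n\ge3$, whose
automorphism groups are $2$-transitive. We do not know whether they always
have the exchange property, so Kone\v cn\'y's question itself remains open.

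\medskip

Apart from the theorems of Thomas and Macpherson, the closest earlier
result is due to Baldwin, Freitag, and Mutchnik~\cite{BFM24}. They proved
Koponen's conjecture that a finitely homogeneous structure with a
\emph{simple} theory is one-based and of finite rank. We assume nothing
about the theory, so neither forking nor its ranks are available. We use
instead the exponent $w$ from Theorem~\ref{thm:growth}, which we call the
\emph{width} of $D$.

In Section~\ref{sec:growth} we prove that width is finite by combining
the dual Ramsey theorem with a count of types. In
Section~\ref{sec:pseudoplanes} we show that a counterexample to
Theorem~\ref{thm:edges} would lead to an infinite descending sequence of
widths. Two ideas are borrowed. Playing a Ramsey theorem against the bound
on the arity goes back to Macpherson~\cite{Mac91}. Obtaining uniform
bounds from the finiteness of the number of types of indiscernible
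sequences, as we do in Lemma~\ref{lem:local}, is central to~\cite{BFM24}.

\section{Preliminaries}\label{sec:prelim}
We write $[n]=\{1,\ldots,n\}$. Throughout, $\str M$ is a finitely
homogeneous structure with domain $M$ whose relations have arity at most
$k$, where $k\ge2$. Its theory is $\omega$-categorical and eliminates
quantifiers. We refer to~\cite{Hod93,Mac11} for background.

\subsection{Imaginaries and algebraic closure}
We work in a large saturated elementary extension $\str U$ of $\str M$.
A \emph{sort} is a quotient of some $U^r$ by an equivalence relation
definable without parameters. The sorts form the structure
$\str U^{\eq}$. An \emph{element} is a member of any sort, and the members
of $U$ are called \emph{real}. A finite tuple of elements can be regarded
as a single element. A \emph{definable set} is a subset of a sort which is
definable with parameters, and a graph is \emph{interpretable} if it is
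isomorphic to one with definable vertex set and edge relation. Every type
over a finite subset of $\str M^{\eq}$ is realised in $\str M^{\eq}$, so it
makes no difference whether we prove our theorems in $\str M$ or in
$\str U$.

We write $Cx$ for $C\cup\{x\}$ and $BC$ for $B\cup C$. We write
$x\equiv_Cx'$, and call $x'$ a \emph{conjugate} of $x$ over $C$, if $x$ and
$x'$ have the same type over $C$. Equivalently, an automorphism fixing $C$
pointwise sends $x$ to $x'$. The set $\acl(C)$ consists of the elements
with finitely many conjugates over $C$. Elements $y,z$ are
\emph{interalgebraic} over $C$ if $\acl(Cy)=\acl(Cz)$. A set $I$ is
\emph{independent} if $x\notin\acl(I\setminus\{x\})$ for every $x\in I$.

We will use three standard facts. The first follows from
$\omega$-categoricity, the second from quantifier elimination, and the
third from Neumann's separation lemma~\cite{Neu76} and compactness.
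\begin{enumerate}[label=(F\arabic*),itemsep=2pt]
\item\label{F:finite} Each sort realises finitely many types over each
finite set. Hence the conjugates of an element over a finite set form a
definable set. Moreover, for all sorts $X,Y$, the sizes
$|\acl(y)\cap X|$, $y\in Y$, have a common finite bound.
\item\label{F:arity} The type of a real tuple is determined by the types
of its subtuples of length at most $k$. In particular, there are
$2^{O(N^k)}$ types of real $N$-tuples.
\item\label{F:move} If $F,Z,Z'$ are countable sets of elements and
$Z\cap\acl(F)=\varnothing$, then some automorphism fixing $F$ pointwise
maps $Z$ to a set disjoint from $Z'$. Consequently, there are
automorphisms $\sigma_q$, $q\in\Q$, fixing $F$ pointwise such that the
sets $\sigma_q(Z)$ are pairwise disjoint.
\end{enumerate}

\subsection{Indiscernible arrays}
For $d\ge0$, a \emph{$d$-array} in a definable set $D$ is a map
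$x\colon\Q^d\to D$. We denote its image by $[x]$ and the origin of $\Q^d$
by $0$. A finite tuple of $d$-arrays is again a $d$-array. Let
$\Gamma_d=\Aut(\Q,<)^d$ act on $\Q^d$ coordinatewise. We say that $x$ is
\emph{indiscernible over $C$} if
\[
 \bigl(x(p^1),\ldots,x(p^r)\bigr)\equiv_C
 \bigl(x(gp^1),\ldots,x(gp^r)\bigr)
\]
for all $p^1,\ldots,p^r\in\Q^d$ and $g\in\Gamma_d$. In other words, the
type on the left depends only on the order types of the $d$ tuples
$(p^1_i,\ldots,p^r_i)$, $i\in[d]$. The following lemma is the usual
consequence of the product Ramsey theorem and compactness.

\begin{lemma}\label{lem:extract}
For every $d$-array $x$ and finite set $C$ there is a $d$-array $x'$,
indiscernible over $C$, such that for all $p^1,\ldots,p^r\in\Q^d$ there is
$g\in\Gamma_d$ with
$(x'(p^1),\ldots,x'(p^r))\equiv_C(x(gp^1),\ldots,x(gp^r))$.
\end{lemma}

We say that $x'$ is \emph{extracted} from $x$ over $C$. Extraction
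preserves any condition on the type of finitely many entries which holds
for all their $\Gamma_d$-translates. For example, a component of $x$ which
is injective, or which depends on only one coordinate, keeps that property.

\begin{lemma}\label{lem:support}
An indiscernible array is injective if and only if it depends on each of
its coordinates.
\end{lemma}
\begin{proof}
Suppose that $x(p)=x(q)$ and $p_i\ne q_i$. Obtain $q'$ from $q$ by
changing $q_i$ to another rational on the same side of $p_i$. By
indiscernibility, $x(q')=x(p)=x(q)$. Using indiscernibility once more, we
see that $x$ does not depend on the $i$-th coordinate. The other
implication is clear.
\end{proof}

\begin{lemma}\label{lem:local}
For every $d\ge0$, all sorts $X,Z$, and every finite set $C$, there is an
integer $L$ with the following property. If $(x,z_1,\ldots,z_m)$ is a
$d$-array in $X\times Z^m$ which is indiscernible over $C$, and the
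elements $z_1(0),\ldots,z_m(0)$ are distinct, then at most $L$ of these
elements belong to $\acl(C[x])$.
\end{lemma}
\begin{proof}
By appending an enumeration of $C$ to each entry of $x$, we may assume
that $C=\varnothing$. Write $X\times Z$ as a quotient of $U^r$. Given an
indiscernible array $(x,z)$ in $X\times Z$, choose representatives of its
entries in $U^r$ and extract an indiscernible array from them. The image
of this array in $X\times Z$ has the same type as $(x,z)$.
By~\ref{F:arity}, the type of an indiscernible array in $U^r$ is
determined by the type of its restriction to $[k]^d$. Hence the
indiscernible $d$-arrays in $X\times Z$ have only finitely many types.

For each of these types in which $z(0)\in\acl([x])$, choose a finite set
of indices whose $x$-entries witness this. Let $P\subseteq\Q^d$ be the
union of the chosen sets. Then $z_s(0)\in\acl([x])$ implies
$z_s(0)\in\acl(x(P))$. As $P$ is a fixed finite set,
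\ref{F:finite} bounds the size of $\acl(x(P))\cap Z$.
\end{proof}

\subsection{The dual Ramsey theorem}
We recall a theorem of Graham and Rothschild~\cite{GR71}.

\begin{theorem}\label{thm:GR}
For all positive integers $j\le e$ and $c$ there is $d$ such that, for
every $c$-colouring of the partitions of $[d]$ into $j$ blocks, there is a
partition of $[d]$ into $e$ blocks whose coarsenings with $j$ blocks all
have the same colour.
\end{theorem}

The \emph{trace} of a word is obtained by deleting all but the first
occurrence of each letter. We will use Theorem~\ref{thm:GR} in the
following form.

\begin{lemma}\label{lem:words}
For every finite alphabet $\Lambda$ and all $e,c\ge1$ there is $d$ such
that, for every $\chi\colon\Lambda^d\to[c]$, there is a surjection
$\pi\colon[d]\to[e]$ for which $\chi(\lambda\circ\pi)$ depends only on the
trace of $\lambda\in\Lambda^e$.
\end{lemma}
\begin{proof}
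A word in $\Lambda^d$ is determined by its trace and by the partition of
$[d]$ into the sets of positions carrying the same letter. Colour a
partition with $j$ blocks by the function which sends each trace of length
$j$ to the $\chi$-colour of the corresponding word. The number of such
functions is bounded independently of $d$. If $d$ is large enough, then
applying Theorem~\ref{thm:GR} once for each $j\le e$ gives a partition into
$e$ blocks such that the colour of a coarsening depends only on its number
of blocks. Let $\pi$ number the blocks in the order of their least
elements. Then $\lambda\circ\pi$ has the same trace as $\lambda$, and the
lemma follows.
\end{proof}

\section{Growth of algebraic closure}\label{sec:growth}
In this section we prove Theorem~\ref{thm:growth} and
Corollary~\ref{cor:exchange}.

\begin{definition}\label{def:width}
A $d$-array $x$ is \emph{generated} if there are a finite set $C$ and
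$1$-arrays $a_1,\ldots,a_d$, in arbitrary sorts, such that
\[
 x(p)\in\acl\bigl(C\,a_1(p_1)\cdots a_d(p_d)\bigr)
 \qquad(p\in\Q^d).
\]
The \emph{width} $w(D)$ of a nonempty definable set $D$ is the supremum of
all $d$ for which there is an injective generated $d$-array in $D$.
\end{definition}

Fixing a coordinate of a generated array gives a generated array. Whenever
we extract an indiscernible array from a generated one, we include the
arrays $p\mapsto a_i(p_i)$ as further components and $C$ among the
parameters. The result is then generated as well.

\subsection{Finiteness of width}
We first bound the independent subsets of an algebraic closure.

\begin{lemma}\label{lem:count}
For every $c$ there is $K$ with the following property. Let $A$ be a set
of $N\ge1$ real elements, and let $I$ be a finite independent subset of a
sort $X$, each member of which has at most $c$ conjugates over $A$. Then
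$|I|\le KN^k$.
\end{lemma}
\begin{proof}
Let $\bar a$ enumerate $A$, and let $T\subseteq I$. The set $I\setminus T$
is disjoint from $\acl(T)$. By~\ref{F:move}, some automorphism $\sigma$
fixing $T$ pointwise maps $I\setminus T$ to a set disjoint from
$\acl(A)\cap X$. The tuple $\bar a_T=\sigma^{-1}(\bar a)$ therefore
satisfies $\acl(\bar a_T)\cap I=T$.

Choose $\ell$ with $2^\ell\ge2c$. The tuples
$(\bar a_{T_1},\ldots,\bar a_{T_\ell})$, where
$T_1,\ldots,T_\ell\subseteq I$, realise $2^{\ell|I|}$ distinct types over
$AI$. An enumeration of $I$ has at most $c^{|I|}$ conjugates over $A$, so
each type over $A$ has at most $c^{|I|}$ extensions to $AI$. Thus our
tuples realise at least $2^{|I|}$ types over $A$. It follows that there
are at least $2^{|I|}$ types of real $(\ell+1)N$-tuples, and
\ref{F:arity} gives the bound.
\end{proof}

We now show that an injective generated array of large dimension contains
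an independent set which is too large for Lemma~\ref{lem:count}.

\begin{proposition}\label{prop:width}
Every nonempty definable set has finite width.
\end{proposition}
\begin{proof}
It suffices to consider a sort $X$, say a quotient of $U^r$. Put $m=k^2$
and list the $(k-1)$-element subsets of $[m]$ as $J_1,\ldots,J_e$. Let
$\Lambda$ be the finite set of order types of $k$-tuples of rationals,
with repetitions allowed. Let $d$ be given by Lemma~\ref{lem:words} for
$\Lambda$, for $e+1$, and for as many colours as there are types of real
$kr$-tuples.

Suppose, for a contradiction, that $x$ is an injective generated $d$-array
in $X$. Choose representatives $\tilde x(p)\in U^r$ of its entries. After
extraction, we may assume that $\tilde x$ is indiscernible. For
$\lambda\in\Lambda^d$, put
\[
 \chi(\lambda)=\tp\bigl(\tilde x(p^1),\ldots,\tilde x(p^k)\bigr),
\]
where $(p^1_i,\ldots,p^k_i)$ has order type $\lambda_i$ for each
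$i\in[d]$. Lemma~\ref{lem:words} gives a surjection
$\pi\colon[d]\to[e+1]$. Define $(e+1)$-arrays $y$ and $\tilde y$ by
$y(q)=x(q\circ\pi)$ and $\tilde y(q)=\tilde x(q\circ\pi)$. Both are
injective and indiscernible.

Fix $n$ and put $\Omega=[n]^m$. For $u\in\Omega$, let $h(u)\in[n^m]$ be the
position of $u$ in the lexicographic order of $\Omega$. For $s\in[e]$, let
$h_s(u)\in[n^{k-1}]$ be the position of $u|_{J_s}$ in the lexicographic
order of $[n]^{J_s}$. These functions have the following property:
\begin{equation}\label{eq:hash}
\parbox{0.82\textwidth}{for all $u^1,\ldots,u^k\in\Omega$ there is
$s\in[e]$ such that $(h_s(u^1),\ldots,h_s(u^k))$ and
$(h(u^1),\ldots,h(u^k))$ have the same order type.}
\end{equation}
Indeed, list the distinct sequences among the $u^j$ in lexicographic
order. For each consecutive pair, mark the first position at which the two
sequences differ. At most $k-1$ positions get marked, and any $J_s$
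containing them works.

Consider the following two families of points of $\Q^{e+1}$:
\begin{align*}
 \alpha_u&=\bigl(h_1(u),\ldots,h_e(u),h_1(u)\bigr),\\
 \beta_u&=\bigl(h_1(u),\ldots,h_e(u),h(u)\bigr)
 \qquad(u\in\Omega).
\end{align*}
Given $u^1,\ldots,u^k$, let $\lambda_i$ be the order type of
$(h_i(u^1),\ldots,h_i(u^k))$. The coordinatewise order types of the points
$\alpha_{u^j}$ form the word $\lambda_1\cdots\lambda_e\lambda_1$.
By~\eqref{eq:hash}, those of the points $\beta_{u^j}$ form the word
$\lambda_1\cdots\lambda_e\lambda_s$ for some $s\in[e]$. These words have
the same trace. By the choice of $\pi$, the tuples
$(\tilde y(\alpha_{u^j}))_{j\in[k]}$ and
$(\tilde y(\beta_{u^j}))_{j\in[k]}$ have the same type.
Applying~\ref{F:arity} and passing to the quotient $X$, we obtain
\begin{equation}\label{eq:same}
 \bigl(y(\alpha_u)\bigr)_{u\in\Omega}\equiv
 \bigl(y(\beta_u)\bigr)_{u\in\Omega}.
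\end{equation}

The elements $y(\beta_u)$ are distinct, and they form an independent set.
To see the latter, add a rational $\varepsilon\in(0,1)$ to the last
coordinate of a single $\beta_u$. Since $h$ is injective and has integer
values, no order relation with another $\beta_v$ changes. Varying
$\varepsilon$ thus gives infinitely many conjugates of $y(\beta_u)$ over
the remaining elements. By~\eqref{eq:same},
$I=\{y(\alpha_u):u\in\Omega\}$ is also an independent set of size $n^m$.

On the other hand, $I\subseteq x([n^{k-1}]^d)$. Take real representatives
of the parameters and of the elements $a_i(q)$, $q\in[n^{k-1}]$, from
Definition~\ref{def:width}. They form a set $A$ of $O(n^{k-1})$ real
elements. By~\ref{F:finite}, the number of conjugates over $A$ of each
member of $I$ is bounded independently of $n$. Lemma~\ref{lem:count} now
gives $n^{k^2}=O(n^{k(k-1)})$, which is false.
\end{proof}

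\subsection{Polynomial growth}
We can now identify the exponent in Theorem~\ref{thm:growth} as the width.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $D$ be definable over a finite set $C$, and put $w=w(D)$. If $x$ is an
injective generated $w$-array in $D$, then the $n^w$ elements of
$x([n]^w)$ are algebraic over a set of $O(n)$ real elements. This gives
the lower bound.

For the upper bound, let $f_d(N)$ be the supremum of all $m$ for which
there are a set $B$ of at most $N$ real elements and a $d$-array
$(a,z_1,\ldots,z_m)$, indiscernible over $BC$, such that
\begin{enumerate}[label=(\roman*),nosep]
\item $a$ has the form $a(p)=(a_1(p_1),\ldots,a_d(p_d))\in U^d$;
\item each $z_s$ is an injective array in $D$;
\item $z_1(0),\ldots,z_m(0)$ are distinct elements of $\acl(BC[a])$.
\end{enumerate}
Clearly $|\acl(A)\cap D|\le f_0(N)$ for every set $A$ of at most $N$ real
elements. It therefore suffices to find constants $L_d$ such that
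\begin{equation}\label{eq:recursion}
 f_{w+1}(N)=0,\qquad f_d(N)\le L_d+Nf_{d+1}(N)\quad(0\le d\le w).
\end{equation}

Suppose that a configuration as above has $m\ge1$. Then $z_1(0)$ is
algebraic over $BC$, the tuple $a(0)$, and finitely many elements $a_i(q)$
with $q\ne0$. Let $J$ be an open interval of $\Q$ which contains $0$ and
none of these $q$. By indiscernibility, for each $p\in J^d$, the element
$z_1(p)$ is algebraic over $BC$, the tuple $a(p)$, and the same elements
$a_i(q)$. Identifying $J$ with $\Q$, we obtain an injective generated
$d$-array in $D$. Hence $d\le w$, which proves the first part
of~\eqref{eq:recursion}.

For the second part, Lemma~\ref{lem:local} gives a constant $L_d$,
independent of $N$, such that at most $L_d$ of the $z_s(0)$ belong to
$\acl(C[a])$. Enumerate $B$ as $b_1,b_2,\ldots$ and put
$B_i=\{b_j:j<i\}$. Each remaining $s$ satisfies
\begin{equation}\label{eq:first}
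 z_s(0)\in\acl(B_ib_iC[a])\setminus\acl(B_iC[a])
\end{equation}
for some $i\le N$. Fix $i$ and let $S$ be the set of all $s$
satisfying~\eqref{eq:first}. We will show that $|S|\le f_{d+1}(N)$.

Put $F=B_iC[a]$ and $Z=\bigcup_{s\in S}[z_s]$. By indiscernibility,
$Z\cap\acl(F)=\varnothing$. Take automorphisms $\sigma_q$ as
in~\ref{F:move} and define
\[
 a_{d+1}(q)=\sigma_q(b_i),\qquad
 z'_s(p,q)=\sigma_q(z_s(p))\quad(s\in S).
\]
The $z'_s$ are injective $(d+1)$-arrays in $D$, and at each index their
values are distinct. By~\eqref{eq:first} and indiscernibility, there is a
finite $P\subseteq\Q^d$ such that
\[
 z'_s(g0,q)\in\acl\bigl(B_iC\,a(gP)\,a_{d+1}(q)\bigr)
 \qquad(s\in S,\ g\in\Gamma_d,\ q\in\Q).
\]
Extraction over $B_iC$ therefore gives a configuration satisfying
(i)--(iii) in dimension $d+1$, with $|S|$ arrays in $D$.
\end{proof}

\begin{remark}\label{rem:groups}
Let $D$ be an infinite definable set with a definable binary operation
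which is injective in each variable. Take an injection $a\colon\Q\to D$.
For every $d\ge1$, the product
$(\cdots(a(p_1)a(p_2))\cdots)a(p_d)$ is a generated array whose value
changes whenever exactly one coordinate changes. Extraction and
Lemma~\ref{lem:support} turn it into an injective generated array,
contrary to Proposition~\ref{prop:width}. Thus $\str M$ interprets no
infinite quasigroup, and in particular we recover Macpherson's theorem.
\end{remark}

\subsection{The exchange property}
\begin{proof}[Proof of Corollary~\ref{cor:exchange}]
In this proof all elements are real. The exchange property makes $\acl$
the closure operator of a matroid on $U$. If the first conclusion fails,
this matroid has a circuit (a minimal dependent set) $Z$ with $|Z|\ge3$.
We will repeatedly use that, by~\ref{F:move}, an element outside
$\acl(F)$ has a conjugate over $F$ outside the closure of any given
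countable set.

We first show that there are arbitrarily large circuits. Fix $x\in Z$ and
extend it to a basis of $Z$. Choosing conjugates of the other basis
elements one at a time, we find a copy $Z'$ of $Z$ over $x$ such that
$Z\cup Z'$ has rank $2|Z|-3$. The set $(Z\cup Z')\setminus\{x\}$ has
$2|Z|-2>|Z|$ elements. After deleting any one of them, the rest still
contain $Z\setminus\{x\}$ or $Z'\setminus\{x\}$. They therefore span $x$,
and hence all of $Z\cup Z'$. So $(Z\cup Z')\setminus\{x\}$ is a circuit.

Now let $\{x,a_1,\ldots,a_d\}$ be a circuit. For $i=1,\ldots,d$ in turn,
replace $a_i$ by elements $a_i(q)$, $q\in\Q$, which are conjugates of
$a_i$ over the set
\[
 F_i=\{a_j(q):j<i,\ q\in\Q\}\cup\{a_j:j>i\}.
\]
Choose each of them outside the closure of $F_i$ and of the conjugates
chosen before it. In the end, the elements $a_i(q)$ form an independent
set, and $(a_1(p_1),\ldots,a_d(p_d))\equiv(a_1,\ldots,a_d)$ for every
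$p\in\Q^d$. Choose $x(p)$ completing this tuple to a circuit. If
$x(p)=x(p')$ and $p_i\ne p'_i$, then $a_i(p_i)$ is algebraic over the other
elements $a_j(q)$, which is impossible. Thus we have an injective
generated $d$-array. As $d$ can be arbitrarily large, this contradicts
Proposition~\ref{prop:width}.

Finally, suppose that $\Aut(\str M)$ is primitive. The sets $\acl(a)$ all
have the same finite size, so they form an invariant partition of $M$ and
must be singletons. The exchange property then implies $\acl(A)=A$ for all
finite $A$, which is equivalent to strong amalgamation. Conversely, this
trivial closure operator has the exchange property.
\end{proof}

\section{Pseudoplanes}\label{sec:pseudoplanes}
In this section we prove Theorems~\ref{thm:edges}
and~\ref{thm:pseudoplane}. Fix a $K_{t,t}$-free graph $\str G$ whose
nonempty vertex set $V$ and edge relation are definable over a finite set
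$C_*$. Throughout the section, $C,C',C_0,C_1$ denote finite sets
containing $C_*$. For $x\in V$, let $w(x/C)$ be the width of the set of
conjugates of $x$ over $C$. By Proposition~\ref{prop:width}, this is an
integer between $0$ and $w(V)$. Put
\[
 b=t\cdot w(V).
\]

\subsection{Comparing widths}
The following lemma is the only place where we use that $\str G$ is
$K_{t,t}$-free. It will be important that $\ell$ does not depend on $C$.

\begin{lemma}\label{lem:compare}
Let $D\subseteq V$ be nonempty and definable over $C_0$. There is an
integer $\ell\ge1$ with the following property. Let $C\supseteq C_0$, let
$x\in V$, and let $Y\subseteq\acl(Cx)$ be a set of neighbours of $x$. For
each $y\in Y$, let $Z_y\subseteq D$ be a set of vertices interalgebraic
with $y$ over $C$. Suppose that
\[
 \Bigl|\bigcup_{y\in Y\setminus Y_0}Z_y\Bigr|\ge\ell
 \qquad\text{for every $Y_0\subseteq Y$ with $|Y_0|\le b$.}
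\]
Then $w(x/C)<w(D)$.
\end{lemma}
\begin{proof}
Choose $\ell$ larger than the constants given by Lemma~\ref{lem:local} for
the set $C_0$ and all $d\le w(V)$, with both sorts equal to the sort of
$V$.

Put $d=w(x/C)$ and take an injective generated $d$-array $\hat x$ of
conjugates of $x$ over $C$. For each $p\in\Q^d$, choose an automorphism
$\tau_p$ fixing $C$ pointwise with $\tau_p(x)=\hat x(p)$. For every $v$ in
the finite set $Y\cup\bigcup_{y\in Y}Z_y$, put $\hat v(p)=\tau_p(v)$. After
extraction, we may assume that the tuple of all these arrays is
indiscernible over $C$. Its value at each $p$ still has the same type over
$C$ as the original tuple of vertices.

Suppose that $t$ of the arrays $\hat y$, $y\in Y$, do not depend on the
$i$-th coordinate. Their values at $0$ are then $t$ distinct vertices, each
adjacent to the infinitely many vertices $\hat x(p)$ with $p$ on the
$i$-th axis. This is impossible. By Lemma~\ref{lem:support}, all but at
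most $d(t-1)\le b$ of the arrays $\hat y$ are therefore injective.

If $\hat y$ is injective and $z\in Z_y$, then $\hat z$ depends on each
coordinate, because $\hat y(p)\in\acl(C\hat z(p))$ for all $p$. So
$\hat z$ is injective too. We thus have at least $\ell$ injective arrays
$\hat z$ in $D$ with distinct values at $0$. By the choice of $\ell$, one
of them satisfies $\hat z(0)\notin\acl(C_0[\hat x])$. By indiscernibility,
$[\hat z]$ is disjoint from $\acl(C_0[\hat x])$.

Apply~\ref{F:move} with $F=C_0[\hat x]$ and $Z=[\hat z]$, and put
$z'(p,q)=\sigma_q(\hat z(p))$. This is an injective $(d+1)$-array in $D$.
If $\bar c$ enumerates $C$, then
\[
 z'(p,q)\in\acl\bigl(\hat x(p)\,\sigma_q(\bar c)\bigr).
\]
Since $\hat x$ is generated, so is $z'$. Hence $w(D)\ge d+1$.
\end{proof}

\subsection{Tame edges and webs}
To apply Lemma~\ref{lem:compare}, we need to add parameters which make new
vertices algebraic over a neighbour of $x$, without making $x$ itself
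algebraic over the neighbours under consideration.

\begin{definition}\label{def:tame}
Let $x$ and $y$ be adjacent vertices.
\begin{enumerate}[label=(\roman*),nosep]
\item The pair $(x,y)$ is \emph{free} over $C$ if $x\notin\acl(Cy)$ and
$y\notin\acl(Cx)$.
\item The pair $(x,y)$ is \emph{tame} over $C$ if $x\notin\acl(Cy)$ and the
following holds for every $C'\supseteq C$: if $\acl(C'y)$ contains a
conjugate of $x$ over $Cy$ but does not contain $x$, then
$y\in\acl(C'x)$.
\end{enumerate}
A \emph{web} at $x$ over $C$ is a set $Y\subseteq\acl(Cx)$ of neighbours of
$x$ such that $x\notin\acl(Cy)$ for all $y\in Y$.
\end{definition}

Freeness and tameness depend only on the type of $(x,y)$ over $C$. If
$(x,y)$ is tame over $C$, then it is tame over each $C'\supseteq C$ with
$x\notin\acl(C'y)$. If $y$ belongs to a web at $x$ over $C$, then $(x,y)$
is trivially tame over $C$.

\begin{lemma}\label{lem:walk}
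Let $Y$ be a nonempty set of neighbours of $x$ such that $(x,y)$ is tame
over $C$ for every $y\in Y$. Then there are $C'\supseteq C$, $y\in Y$, and
$z\equiv_{Cy}x$ such that
\begin{enumerate}[label=(\alph*),nosep]
\item\label{walk:keep} $x\notin\acl(C'y')$ whenever $y'$ is a conjugate
over $Cx$ of a member of $Y$;
\item\label{walk:gain} $z\in\acl(C'y)$ and $y\in\acl(C'x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a walk $x_0,y_0,x_1,\ldots,y_{s-1},x_s$ with $s\ge0$ \emph{good} if
$x_0\equiv_Cx$ and, for each $i<s$,
\begin{gather*}
 (x_i,y_i)\equiv_C(x_{i+1},y_i)\equiv_C(x,y)\quad\text{for some }y\in Y,\\
 x_i\in\acl(Cx_0y_i),\qquad x_{i+1}\notin\acl(Cx_0y_i).
\end{gather*}
In a good walk, tameness of $(x_{i+1},y_i)$, applied to the set $Cx_0$,
gives $y_i\in\acl(Cx_0x_{i+1})$. Consequently,
\[
 \acl(Cx_0x_i)\subseteq\acl(Cx_0y_i)\subsetneq\acl(Cx_0x_{i+1}).
\]
Thus $x_0,\ldots,x_s$ are distinct vertices of $\acl(Cx_0x_s)$, and
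\ref{F:finite} bounds $s$. Choose a good walk with $s$ maximal.

We claim that there is no vertex $y_s$ with $x_s\in\acl(Cx_0y_s)$ and
$(x_s,y_s)\equiv_C(x,y)$ for some $y\in Y$. Otherwise, $x_s$ would have
infinitely many conjugates over $Cy_s$. Taking as $x_{s+1}$ one of them
outside the finite set $\acl(Cx_0y_s)\cap V$, we would obtain a longer good
walk. In particular, the claim implies $s\ge1$.

After applying an automorphism fixing $C$ pointwise, we may assume that
$(x_s,y_{s-1})=(x,y)$ with $y\in Y$. Put $C'=Cx_0$ and $z=x_{s-1}$. The
claim gives~\ref{walk:keep}, and the last step of the walk
gives~\ref{walk:gain}.
\end{proof}

We say that Lemma~\ref{lem:walk} \emph{selects} $y$. If the selected vertex
already belongs to $\acl(Cx)$, we say that it receives the \emph{partner}
$z$. In this case $z\equiv_{Cy}x$ gives
\begin{equation}\label{eq:partner}
 z\equiv_Cx,\qquad y\in\acl(Cz),\qquad z\in\acl(C'y)\setminus\acl(Cy).
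\end{equation}
Hence $y$ and $z$ are interalgebraic over $C'$ and over every larger set.
Moreover, if we apply the lemma repeatedly, each time replacing $C$ by
$C'$, then the partners received by any one vertex are distinct.

\begin{lemma}\label{lem:web}
Every web has fewer than $(b+1)(w(V)+1)$ members.
\end{lemma}
\begin{proof}
Let $Y$ be a web at $x$ over $C_0$ with $|Y|\ge b+1$. We will find
$C\supseteq C_0$ with $w(x/C)<w(x/C_0)$, together with a web of size
$|Y|-b-1$ at $x$ over $C$. The lemma follows, because the width can
decrease at most $w(V)$ times.

Let $D$ be the set of conjugates of $x$ over $C_0$, and let $\ell$ be given
by Lemma~\ref{lem:compare}. Starting with $C=C_0$, repeatedly apply
Lemma~\ref{lem:walk} to the current web and replace $C$ by $C'$.
By~\ref{walk:keep}, it remains a web, and one of its members receives a
partner. As soon as a member has received $\ell$ partners, \emph{retire}
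it, that is, remove it from the web. Stop when $b+1$ members have been
retired, which takes finitely many steps.

The remaining members form a web of the required size over the final set
$C$. Each retired vertex lies in $\acl(Cx)$ and, by~\eqref{eq:partner}, is
interalgebraic over $C$ with $\ell$ distinct vertices of $D$.
Lemma~\ref{lem:compare}, applied to the $b+1$ retired vertices and their
partners, gives $w(x/C)<w(D)=w(x/C_0)$.
\end{proof}

\subsection{Excluding free edges}
We are now ready to prove the remaining two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Suppose, for a contradiction, that some pair of adjacent vertices is free
over $C_*$. Among all triples $(x,y,C_0)$ such that $(x,y)$ is free over
$C_0$, choose one with $w(x/C_0)$ minimal. Let $D$ be the set of conjugates
of $x$ over $C_0$, and let $\ell$ be given by Lemma~\ref{lem:compare}.

We first find $C_1\supseteq C_0$ over which $(x,y)$ is both free and tame.
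Suppose that it is free but not tame over some $C\supseteq C_0$. By
Definition~\ref{def:tame}, there is $C'\supseteq C$ over which it is still
free and such that $\acl(C'y)$ contains some $x'\equiv_{Cy}x$. This $x'$
is a neighbour of $y$, belongs to $D$, and does not belong to $\acl(Cy)$.
If, starting from $C_0$, we could repeat this step $\ell+b$ times, we would
reach a set $C$ over which $(x,y)$ is free and $y$ has $\ell+b$ neighbours
in $D\cap\acl(Cy)$. Apply Lemma~\ref{lem:compare} to the vertex $y$ and
these neighbours, with $Z_{x'}=\{x'\}$. It gives $w(y/C)<w(D)=w(x/C_0)$.
As $(y,x)$ is free over $C$, this contradicts minimality. Hence $C_1$
exists.

Next, we run a process which maintains a set $C\supseteq C_1$, a web $Y$ at
$x$ over $C$, and a neighbour $y$ of $x$ such that $(x,y)$ is free and tame
over $C$. Initially $C=C_1$ and $Y=\varnothing$. In each step, apply
Lemma~\ref{lem:walk} to $Y\cup\{y\}$, obtaining $C'$, and proceed as
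follows.
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item If a member of $Y$ is selected, it receives a partner. If this is its
$\ell$-th partner, retire it from $Y$.
\item If $y$ is selected, add it to $Y$. It differs from all current and
retired members of $Y$, since they belong to $\acl(Cx)$ and $y$ does not.
\end{enumerate}
In both cases, \ref{walk:keep} and~\ref{walk:gain} show that the new set
$Y$ is a web at $x$ over $C'$. Since $y\notin\acl(Cx)$, we can choose
$y'\equiv_{Cx}y$ outside $\acl(C'x)$. By~\ref{walk:keep}, the pair $(x,y')$
is free over $C'$. It is tame over $C$, and hence over $C'$. Replace $C$ by
$C'$ and $y$ by $y'$, and continue.

The process never halts. By Lemma~\ref{lem:web}, the size of $Y$ stays
bounded, and each member receives at most $\ell$ partners. Thus only
finitely many consecutive steps can pass without a retirement, and
eventually $b+1$ vertices have been retired. Each of them lies in
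$\acl(Cx)$ and is interalgebraic over the current set $C$ with $\ell$
distinct vertices of $D$. Lemma~\ref{lem:compare} gives
$w(x/C)<w(x/C_0)$. But the current pair $(x,y)$ is free over $C$, which
again contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudoplane}]
A sparse graph is $K_{t,t}$-free for large $t$. So is an interpretable weak
pseudoplane, since~\ref{F:finite} gives a uniform bound on the number of
points shared by two lines. It therefore suffices to show that our graph
$\str G$ has a vertex of finite degree.

Using~\ref{F:finite}, choose $x\in V$ with $|\acl(C_*x)\cap V|$ maximal, and
let $y$ be a neighbour of $x$. By Theorem~\ref{thm:edges}, either
$y\in\acl(C_*x)$ or $\acl(C_*x)\subseteq\acl(C_*y)$. In the second case,
maximality also gives $y\in\acl(C_*x)$. Hence all neighbours of $x$ lie in
the finite set $\acl(C_*x)\cap V$.
\end{proof}

\begin{remark}\label{rem:linear}
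Theorem~\ref{thm:edges} also shows that every interpretable $K_{t,t}$-free
graph is sparse. Indeed, orient each edge towards an endpoint which is
algebraic over the other endpoint and $C_*$. By~\ref{F:finite}, the
out-degrees are bounded.
\end{remark}

\section{Concluding remarks and open questions}\label{sec:conclusion}
\subsection{The exponent and the arity of algebraic closure}
Every positive integer occurs as the exponent in Theorem~\ref{thm:growth}
with $D=M$, even in a binary language. Take $\Q^w$ with the $w$ relations
$x_i<y_i$. This structure is homogeneous, and the algebraic closure of $N$
points of the diagonal is a grid with $N^w$ points. In the other direction,
the proof of Proposition~\ref{prop:width} bounds $w(M)$ in terms of the
language alone. That bound comes from the dual Ramsey theorem and is
unlikely to be close to optimal.

Polynomial growth would have a simple explanation if the following
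question had a positive answer.

\begin{question}
Let $\str M$ be finitely homogeneous. Is there $r$ such that, for every
finite $A\subseteq M$, each element of $\acl(A)\cap M$ is algebraic over at
most $r$ elements of $A$?
\end{question}

\subsection{Hypertournaments}
By Theorem~\ref{thm:pseudoplane} and Remark~\ref{rem:groups}, a
counterexample to the classification conjectured in~\cite{Kon26} cannot be
obtained by encoding a pseudoplane or an infinite group in a
hypertournament. By Corollary~\ref{cor:exchange}, the strong amalgamation
question from~\cite{Kon26} is equivalent to the following one.

\begin{question}
Does algebraic closure have the exchange property in every countably
infinite homogeneous $n$-hypertournament with $n\ge3$?
\end{question}

A positive answer has to use more than primitivity. The $2$-element subsets
of a countably infinite set carry a primitive finitely homogeneous
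structure in which $\{1,3\}$ is algebraic over $\{1,2\}$ and $\{2,3\}$.

\end{document}
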